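\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\CC}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\q}{\mathfrak q}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\el}{\mathfrak l}
\newcommand{\ug}{\mathfrak u}
\newcommand{\z}{\mathfrak z}
\newcommand{\f}{\mathfrak f}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\U}{{\rm U}}
\newcommand{\Sr}{{\rm S}}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Nc}{\mathcal N}
\newcommand{\otr}{\operatorname{otr}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
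\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ep}{\epsilon}

\begin{document}

\title{\Large\bf The Feigin--Frenkel centre of the queer Lie superalgebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the centre of the affine vertex superalgebra of the queer Lie superalgebra $\q_n$ for all $n$. Its Harish-Chandra image is generated by the coefficients of an explicit pseudo-differential operator. We identify the centre with a ring of symplectic invariants, which gives its defining relations and its character. Casimir elements and commuting Gaudin Hamiltonians follow. In the Appendix, we disprove a conjecture of Molev, Nurcombe and Ragoucy on orthosymplectic shift-of-argument subalgebras.
\end{abstract}

\section{Introduction}

Molev, Nurcombe and Ragoucy \cite{mnr} recently computed the Harish-Chandra images of Segal--Sugawara vectors for the orthosymplectic and general linear Lie superalgebras. The aim behind such computations is to determine the whole {\em centre}
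\[
\z(\wh\g)=\{S\in V(\g)\mid \g[t]\,S=0\}
\]
of the vacuum module $V(\g)$ at the critical level. For a simple Lie algebra, Feigin and Frenkel \cite{ff,f} proved that the centre is a free differential algebra, identified by the Harish-Chandra homomorphism with a classical $\mathcal W$-algebra. Super versions of this theorem were conjectured in \cite{mr,mm,mnr}. They were established for $\gl_{1|1}$ in \cite{mm}, for $\gl_{2|1}$ in \cite{an} and for $\gl_{n|1}$ in \cite{afn}. In all these cases the degree of atypicality is at most one.

In this paper we prove a Feigin--Frenkel theorem in all ranks for the other super-analogue of $\gl_n$, the queer Lie superalgebra $\q_n$, whose atypicality is unbounded. This superalgebra has no even invariant form, and its Cartan subalgebra is not abelian. There is thus no quadratic Sugawara vector and no level to deform. We know of no earlier construction of Segal--Sugawara vectors for $\q_n$ beyond those coming from its centre, and of no conjectural description of $\z(\wh\q_n)$.

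We show that the Harish-Chandra image of $\z(\wh\q_n)$ is generated by the coefficients of
\[
(\tau-\mu_n)^{-1}(\tau+\mu_n)\cdots(\tau-\mu_1)^{-1}(\tau+\mu_1);
\]
see Theorem~\ref{thm:main}. We also show that $\z(\wh\q_n)$ is a ring of vector invariants of ${\rm Sp}_{2m}$, where $m=\lfloor n/2\rfloor$ (Theorem~\ref{thm:sp}). Its relations are therefore Pfaffians, and its character is a sum of Schur functions.

The closest earlier result is that of \cite{afn}, where the centre for $\gl_{n|1}$ is described by pseudo-differential operators. Our proof borrows several other ideas. Describing the image by one condition for each simple root goes back to \cite{ff}. Lifting classical invariants by controlling cohomology follows the approach of \cite{ft}, and we compute the stable cohomology by the method of Loday, Quillen and Tsygan \cite{lq}. The Pfaffian identities of Section~\ref{subsec:pf} are those of the Moutard transformation and the BKP hierarchy \cite{atn,h}. We prove them in the form we need.

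The Appendix returns to the setting of \cite{mnr} and shows that \cite[Conjecture~5.3]{mnr} fails for $\osp_{2m|2n}$ with $m\geqslant2$ and $n\geqslant1$. We do not treat the centres for $\gl_{m|n}$ and $\osp_{M|2n}$ in general. Also, our generators for $\q_n$ are specified by their Harish-Chandra images. We have closed formulas for the vectors themselves only in degrees one and three.

\section{Main theorems}

\subsection{Notation and definitions}

Let $Q_n={\rm Mat}_n\otimes\CC[\gamma]$, where $\gamma$ is odd and $\gamma^2=1$. With the supercommutator, this associative superalgebra becomes $\g=\q_n$. It has the basis $E_{ij}=e_{ij}$, $F_{ij}=e_{ij}\gamma$, with
\[
\begin{gathered}{}
[E_{ij},E_{kl}]=\delta_{jk}E_{il}-\delta_{il}E_{kj},\qquad
[E_{ij},F_{kl}]=\delta_{jk}F_{il}-\delta_{il}F_{kj},\\
[F_{ij},F_{kl}]=\delta_{jk}E_{il}+\delta_{il}E_{kj}.
\end{gathered}
\]
The {\em odd trace} is $\otr(a+b\gamma)=\tr b$. Write $\g=\n_-\oplus\h\oplus\n_+$ for the decomposition into lower triangular, diagonal and upper triangular parts.

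The Killing form of $\g$ vanishes, so the critical level is zero. Put $X[r]=Xt^r$, and put $\mathfrak a_-=t^{-1}\mathfrak a[t^{-1}]$ for a subalgebra $\mathfrak a\subset\g$. The vacuum module is
\[
V(\g)=\U(\g[t,t^{-1}])/\U(\g[t,t^{-1}])\,\g[t]\cong\U(\g_-).
\]
The centre $\z(\wh\g)$ is a subalgebra of $\U(\g_-)$, stable under the derivation $\tau=-d/dt$. Its elements are the {\em Segal--Sugawara vectors}. We write $f'=\tau(f)$ and $f^{(a)}=\tau^a(f)$.

The {\em weight} grading is defined by giving $X[-r]$ weight $r$. The words {\em degree} and {\em symbol} refer to the canonical filtration of $\U(\g_-)$. Symbols of Segal--Sugawara vectors lie in $\Sr(\g_-)^{\g[t]}$, where $\g_-$ is identified with $\g[t,t^{-1}]/\g[t]$.

\subsection{Harish-Chandra homomorphism}

Let $\U(\g_-)^0$ be the subalgebra of invariants of all the $E_{ii}$. Its intersections with $(\n_+)_-\U(\g_-)$ and with $\U(\g_-)(\n_-)_-$ coincide. Projection along this ideal is the {\em Harish-Chandra homomorphism}
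\[
\f:\U(\g_-)^0\to\U(\h_-).
\]
It commutes with $\tau$. The target is noncommutative, but it contains the polynomial algebra
\[
\Pi_n=\CC[\mu_i^{(a)}\mid 1\leqslant i\leqslant n,\ a\geqslant0],\qquad \mu_i=E_{ii}[-1].
\]
Using the rule $\tau f=f\tau+f'$, define $W_k\in\Pi_n$ by
\begin{equation}\label{lax}
(\tau-\mu_n)^{-1}(\tau+\mu_n)\cdots(\tau-\mu_1)^{-1}(\tau+\mu_1)=1+\sum_{k\geqslant1}W_k\,\tau^{-k}.
\end{equation}
Then $W_k$ has weight $k$. Its top degree part is the Schur $Q$-function $q_k$, defined by
\begin{equation}\label{qk}
\sum_{k\geqslant0}q_ku^k=\prod_{i=1}^n\frac{1+\mu_iu}{1-\mu_iu}
=\exp\sum_{r\ \rm odd}\frac{2p_ru^r}{r},\qquad p_r=\sum_i\mu_i^r.
\end{equation}

\begin{thm}\label{thm:main}
For every $n\geqslant1$, the map $\f$ is a degree-preserving isomorphism of $\z(\wh\q_n)$ onto the differential subalgebra of $\Pi_n$ generated by $W_1,W_3,W_5,\dots$. This subalgebra contains all $W_k$.
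\end{thm}

Hence there are unique Segal--Sugawara vectors $S_k$ with $\f(S_k)=W_k$, and $S_1,S_3,S_5,\dots$ generate $\z(\wh\q_n)$ as a differential algebra. We have $S_1=2\sum_iE_{ii}[-1]$. We will also see that
\begin{equation}\label{psi}
\Psi=\tr\,(EEE-EFF+FEF-FFE)
\end{equation}
is a Segal--Sugawara vector, where $E$ and $F$ are the matrices with entries $E_{ij}[-1]$ and $F_{ij}[-1]$.

\subsection{Symplectic invariants}

Let $v_0,v_1,\dots$ be vector variables in the symplectic space $\CC^{2m}$, and let $u_1,u_2,\dots$ be scalar variables. Give $u_a$ and $v_a$ weight $a$.

\begin{thm}\label{thm:sp}
There are isomorphisms of graded algebras
\[
\z(\wh\q_{2m})\cong\CC[v_0,v_1,\dots]^{{\rm Sp}_{2m}},\qquad
\z(\wh\q_{2m+1})\cong\CC[u_1,u_2,\dots]\otimes\CC[v_1,v_2,\dots]^{{\rm Sp}_{2m}}.
\]
\end{thm}

The fundamental theorems for the symplectic group \cite{gw} now give a presentation and a character formula.

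\begin{cor}
The algebra $\z(\wh\q_n)$ is a normal domain. It is generated by the entries of a skew-symmetric matrix $[K_{ab}]_{a,b\geqslant0}$, with $K_{ab}$ of weight $a+b$. For $n=2m$, the defining relations are the principal Pfaffians of size $2m+2$. For $n=2m+1$, they are those among these Pfaffians which avoid the index $0$. The respective characters are
\[
\sum_\lambda s_\lambda(1,q,q^2,\dots)\qquad\text{and}\qquad
\prod_{j\geqslant1}(1-q^j)^{-1}\sum_\lambda s_\lambda(q,q^2,\dots),
\]
summed over the Young diagrams whose columns have even length at most $2m$.\qed
\end{cor}

We give two applications before proving the theorems in Section~\ref{sec:proof}.

\section{Casimir elements}

Let $C_k\in\U(\g)$ be the image of $S_k$ under the homomorphism $X[-r]\mapsto X$. It is central because $S_k$ is $\g$-invariant.

\begin{cor}\label{cor:cas}
The eigenvalues $C_k(\lambda)$ in a module of highest weight $\lambda$ are given by the following identity of series in $u^{-1}$:
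\[
1+\sum_{k\geqslant1}\frac{C_k(\lambda)}{(u-1)\cdots(u-k)}=\prod_{i=1}^n\frac{u+\lambda_i}{u-\lambda_i}.
\]
The elements $C_1,C_3,\dots$ generate the centre of $\U(\q_n)$.
\end{cor}

\begin{proof}
In \eqref{lax}, put $\mu_i=\lambda_i/z$ and $\tau=-\partial_z$, and apply both sides to $z^{-u}$. This gives the formula for modules of lowest weight $\lambda$. Conjugation by the order-reversing permutation fixes $C_k$ and exchanges $\n_+$ with $\n_-$. As the product is symmetric in $\lambda$, the formula also holds for highest weights.

By \cite{s1}, taking eigenvalues identifies the centre with the algebra generated by the odd power sums of $\lambda$. The top degree part of $C_k(\lambda)$ is $q_k(\lambda)$, so the last claim follows from \eqref{qk}.
\end{proof}

\section{Gaudin Hamiltonians and shift-of-argument subalgebras}

We use the constructions of \cite{ffr,r}. Fix distinct nonzero numbers $z_1,\dots,z_\ell$ and a functional $\chi\in\g^*$ which is zero on odd elements. Define homomorphisms $\psi_u:\U(\g_-)\to\U(\g)^{\otimes\ell}$ by
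\begin{equation}\label{ev}
\psi_u(X[-r])=\sum_{a=1}^\ell\frac{X_a}{(z_a-u)^r}+\delta_{r1}\chi(X),
\end{equation}
where $X_a$ denotes $X$ in the $a$-th factor. For $\ell=1$, put $\Ac_\chi=\psi_0(\z(\wh\g))$. Let $\overline\Ac_\chi\subset\Sr(\g)$ be generated by the derivatives $\partial_\chi^jP$, where $P\in\Sr(\g)^\g$ and $j\geqslant0$.

\begin{cor}
The elements $\psi_u(S_k)$ commute for all $k$ and $u$. Moreover, $\gr\Ac_\chi\supset\overline\Ac_\chi$.
\end{cor}

\begin{proof}
The Taylor expansion of $\psi_u(S)$ is $\psi_0(e^{u\tau}S)$, and $\z(\wh\g)$ is commutative. This proves the first claim. For $\ell=1$, it also shows that $\Ac_\chi$ contains the coefficient of each power $(z_1-u)^{-j}$ in $\psi_u(S_k)$. This coefficient has degree at most $j$. Its component of degree $j$ is $\partial_\chi^{k-j}P_k/(k-j)!$, where $P_k\in\Sr^k(\g)$ is the symbol of $S_k$. The $P_k$ generate $\Sr(\g)^\g$ by \cite{s1} and \eqref{qk}.
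\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:sp}}\label{sec:proof}

We first relate the centres for different ranks. Next we construct many Segal--Sugawara vectors in large rank. A calculation for $n=2$ then places the Harish-Chandra image inside a ring of ${\rm GL}_n$-invariants, and a dimension count shows that it fills this ring.

\subsection{Reduction to Levi subalgebras}

Let $\el=\q_{n_1}\oplus\dots\oplus\q_{n_s}$ be a block diagonal subalgebra of $\g$. The {\em Chevalley projection} $\bar\f:\Sr(\el_-)\to\Pi_n$ sends all $F_{ij}[-r]$, and all $E_{ij}[-r]$ with $i\ne j$, to zero. Call these the transverse variables.

\begin{lemma}\label{lem:chev}
The map $\bar\f$ is injective on $\Sr(\el_-)^{\el[t]}$. In particular, all invariants are even.
\end{lemma}

\begin{proof}
Let $P\ne0$ be an invariant with $\bar\f(P)=0$. Let $P_k$ be its component of lowest degree $k\geqslant1$ in the transverse variables. Choose a transverse variable $X_{ij}[-r]$ occurring in $P_k$, with $X\in\{E,F\}$ and $r$ maximal. The component of $X_{ji}[r-1]\,P$ of transverse degree $k-1$ is
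\[
(\mu_j\mp\mu_i)\,\frac{\partial P_k}{\partial X_{ij}[-r]},
\]
with the minus sign for $X=E$. It is nonzero, a contradiction.
\end{proof}

Write $V=V(\g)$. Let $\ug$ be the strictly block upper triangular subalgebra, let $\mathfrak t$ be the centre of $\el_{\bar0}$, and put $J=\ug_-V$. The $\mathfrak t$-invariant part of $V/J$ is $\U(\el_-)=V(\el)$. Let $\f_\el:V\to V(\el)$ be the projection onto it. On $\U(\g_-)^0$ we have $\f_\h=\f$ and $\f=\f\circ\f_\el$.

Consider the invariant form $\kappa(y,l)=\str_\ug(\ad y\,\ad l)$ on $\el$. The $\el_{\bar0}$-modules $\ug_{\bar0}$ and $\ug_{\bar1}$ are isomorphic. Therefore $\str_\ug\ad l=0$ for all $l\in\el$, and the kernel of $\kappa$ contains $\el_{\bar0}$. Being an ideal, this kernel contains $[\el,\el]$.

It follows that for $y\in\el$ and $k\geqslant0$ the rule
\[
D_{y,k}:\ l[r]\mapsto k\,\delta_{r,-k}\,\kappa(y,l)
\]
defines an odd derivation of $\U(\el[t,t^{-1}])$, which is zero for even $y$. It acts on $V(\el)$ and supercommutes with $\el[t]$. We will also use the derivation $\sigma=-t^2d/dt$, which acts on $V$ and on $V(\el)$.

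\begin{lemma}\label{lem:key}
If $S\in V$ is $\g$-invariant and $y\in\el$, then
\[
\f_\el(y[1]S)=(y[1]+D_{y,1})\,\f_\el(S)\qquad\text{and}\qquad \f_\el(\sigma S)=\sigma\,\f_\el(S).
\]
\end{lemma}

\begin{proof}
Put $J_2=t^{-2}\ug[t^{-1}]V+\ug_-J$. Both $J$ and $J_2$ are stable under $\ug[0]$, while $y[1]$ and $\sigma$ map $J_2$ into $J$. The Poincar\'e--Birkhoff--Witt theorem gives $J/J_2\cong\ug[-1]\otimes V/J$.

Choose homogeneous bases $\{u_a\}$ of $\ug$ and $\{l_b\}$ of $\el$, the former consisting of $\mathfrak t$-weight vectors. Write
\[
S\equiv S_0+\sum_au_a[-1]\,S^a\pmod{J_2},\qquad S_0=\f_\el(S).
\]
The $\mathfrak t$-weight of $S^a$ is nonzero, so $\f_\el(S^a)=0$.

Let $\partial_b$ be the left derivation of $\U(\el_-)$ given by $l_c[-r]\mapsto\delta_{bc}\delta_{r1}$. Denote parities by bars. For homogeneous $u\in\ug$ we have, modulo $J_2$,
\[
0=u[0]S\equiv\sum_b[u,l_b][-1]\,\partial_bS_0+\sum_a[u,u_a][-1]\,S^a
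+\sum_a(-1)^{\bar u\bar u_a}u_a[-1]\,u[0]S^a .
\]
Apply $1\otimes\f_\el$ and take the coefficient of $u_a[-1]$. We get
\begin{equation}\label{coef}
\f_\el(u[0]S^a)=-(-1)^{\bar u\bar u_a}\sum_b[u,l_b]^a\,\partial_bS_0,
\end{equation}
where the superscript on the bracket denotes its $u_a$-coordinate.

Modulo $J$, we also have
\[
y[1]S\equiv y[1]S_0+\sum_a[y,u_a][0]S^a,\qquad
\sigma S\equiv\sigma S_0+\sum_au_a[0]S^a.
\]
By \eqref{coef}, the projections of the two sums are $\sum_b\kappa(y,l_b)\,\partial_bS_0$ and $\sum_b\str_\ug(\ad l_b)\,\partial_bS_0$. The first is $D_{y,1}S_0$ and the second is zero.
\end{proof}

Let $\varrho:\Pi_{n+1}\to\Pi_n$ be the differential homomorphism with $\mu_1\mapsto0$ and $\mu_{i+1}\mapsto\mu_i$.

\begin{prop}\label{prop:levi}
We have $\f_\el(\z(\wh\g))\subset\z(\wh\q_{n_1})\otimes\dots\otimes\z(\wh\q_{n_s})$. The map $\f$ embeds $\z(\wh\g)$ into $\Pi_n$, and the top degree part of $\f(S)$ is the Chevalley projection of the symbol of $S$. Moreover, $\varrho\,\f(\z(\wh\q_{n+1}))\subset\f(\z(\wh\q_n))$.
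\end{prop}

\begin{proof}
Put $\wt y[k]=y[k]+D_{y,k}$, so that $[\sigma,\wt y[k]]=-k\,\wt y[k+1]$. The centre $\z(\wh\g)$ is $\sigma$-stable. By Lemma~\ref{lem:key}, its image under $\f_\el$ is $\sigma$-stable and is killed by $\wt y[0]$ and $\wt y[1]$. Hence this image lies in the joint kernel $Z$ of all $\wt y[k]$.

Since $D_{y,k}$ lowers the degree, symbols of elements of $Z$ are $\el[t]$-invariant. So $Z$ is purely even by Lemma~\ref{lem:chev}. The odd operators $D_{y,k}$ preserve $Z$, and therefore kill it. Thus $Z\subset V(\el)^{\el[t]}$, which proves the first claim.

Lemma~\ref{lem:chev} gives $\z(\wh\q_1)=\Pi_1$. Taking $\el=\h$ and using that lemma again, we get the second claim. For the third, take $\el=\q_1\oplus\q_n\subset\q_{n+1}$.
\end{proof}

\subsection{Existence in large rank}

In this subsection $\g=\q_N$. Consider the complex
\[
C^p={\rm Hom}_\g\big(\Lambda^p(t\g[t]),\Sr(\g_-)\big)
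\]
of invariant Chevalley--Eilenberg cochains. Its zeroth cohomology is $\Sr(\g_-)^{\g[t]}$. Extend the weight grading by giving the coordinates on $\g[k]$ weight $k$.

The invariant form $\otr(XY)$ is odd and nondegenerate. Using it, collect the generators of the algebra of all cochains into two $Q_N$-valued series
\[
\Theta(z)=\sum_{a\geqslant0}\Theta_az^a,\qquad \ep(z)=\sum_{k\geqslant1}\ep_kz^k.
\]
The entries of $\Theta_a$ are the elements $X[-a-1]$, and those of $\ep_k$ are the coordinates on $\g[k]$. Both series are odd for the total parity. The differential is
\[
d\ep=-\ep^2,\qquad d\Theta=-\ep\Theta-\Theta\ep.
\]

Sergeev duality \cite{s2}, \cite[Sec.~3.4]{cw} says that for $k\leqslant N$ the algebra ${\rm End}_\g\big((\CC^{N|N})^{\otimes k}\big)$ is the Sergeev algebra, of dimension $2^kk!$. As a $\g$-module, ${\rm End}\,\CC^{N|N}$ is the sum of $\g$ and its parity shift. So the invariant $k$-linear forms on $\g$ form a space of dimension $k!$.

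A permutation of $k$ letters gives such a form, the product of odd traces along its cycles. Evaluation on the matrix units of a permutation, with one factor $\gamma$ in each cycle, shows that these forms are independent. Hence they form a basis.

Let $\Nc$ be the span of the symbols $\otr w$, where $w$ is a nonempty word in the letters $\Theta_a,\ep_k$, modulo graded cyclicity. It is a complex. Every letter has positive weight, so in weights at most $N$ the complex $C^\bullet$ is the free supercommutative algebra on $\Nc$.

\begin{lemma}\label{lem:stable}
The following hold in weights at most $N$.

{\rm(i)} The algebra $\Sr(\g_-)^{\g[t]}$ is freely generated by elements whose Chevalley projections are the $p_r^{(a)}$, with $r$ odd and $a\geqslant0$. In particular, these $p_r^{(a)}$ satisfy no relations.

{\rm(ii)} If $\phi:t\g[t]\to\Sr(\g_-)$ is a parity-preserving invariant cocycle with $\bar\f\,\phi(E_{NN}[1])=0$, then $\phi$ is a coboundary in $C^\bullet$.
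\end{lemma}

\begin{proof}
Let $\Nc_r$ be spanned by the words with $r$ letters $\Theta$. For $r\geqslant1$, it is the space of coinvariants of a cyclic group acting on the complex $\wt\Nc_r$ of cyclic words with one marked $\Theta$. So $H(\wt\Nc_r)\to H(\Nc_r)$ is onto.

In the graded dual of $\wt\Nc_r$, replace a letter $\Theta_a$ in the $i$-th place by $z_i^a$, and a letter $\ep_k$ by $z^k$. The differential then multiplies two cyclically adjacent letters, at least one of which is an $\ep$. Thus the dual complex is $B_1\otimes\dots\otimes B_r$, with tensor products over $\CC[z_1,\dots,z_r]$. Here $B_i$ is the normalized bar resolution of the $\CC[z]$-bimodule $\CC[z]$, extended so that the two actions of $z$ become $z_i$ and $z_{i+1}$, with $z_{r+1}=z_1$.

The bar resolution is homotopy equivalent to its two-term subcomplex with differential $z\otimes1-1\otimes z$. We therefore obtain the Koszul complex of $z_1-z_2,\dots,z_r-z_1$. Its homology is a copy of $\CC[z_1]$ in degree $0$ and another in degree $1$. The latter is generated by the signed sum of the $r$ insertions of one letter $\ep_1$.

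The coefficients of $\Theta(z)^r$ and of $\Theta(z)^r\ep'(z)$ are cocycles in $\wt\Nc_r$ which pair nondegenerately with these classes. Consequently, $H^0(\Nc)$ and $H^1(\Nc)$ are spanned by the coefficients of
\[
\otr\Theta(z)^r\quad(r\geqslant1)\qquad\text{and}\qquad\otr\big(\Theta(z)^r\ep'(z)\big)\quad(r\geqslant0),
\]
respectively. The case $r=0$ is immediate.

For even $r$, the first series vanishes by graded cyclicity. For odd $r$, its coefficients project to nonzero multiples of the linearly independent polynomials $p_r^{(a)}$. The K\"unneth formula and Lemma~\ref{lem:chev} now give (i).

The coefficients of the second series preserve parity exactly when $r$ is odd. By the K\"unneth formula again, $\phi$ is cohomologous to
\[
\sum_{r\ {\rm odd}}\ \sum_{a\geqslant0}f_{r,a}\ \partial_z^a\otr\big(\Theta(z)^r\ep'(z)\big)\big|_{z=0},
\qquad f_{r,a}\in\Sr(\g_-)^{\g[t]}.
\]
The Chevalley projection of any coboundary vanishes on $E_{NN}[1]$. So the hypothesis gives
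\[
\sum_{r,a}\pm\,\bar\f(f_{r,a})\,(\mu_N^r)^{(a)}=0.
\]
Suppose that some $f_{r,a}$ is nonzero, and take the least such $r$. The component of degree $r$ in $\mu_N$ and its derivatives shows that $\bar\f(f_{r,a})$ vanishes at $\mu_N=0$ for every $a$. But $f_{r,a}$ has weight less than $N$, so (i) for $\q_{N-1}$ gives $f_{r,a}=0$. This contradiction proves (ii).
\end{proof}

\begin{prop}\label{prop:lift}
Every element $P\in\Sr(\g_-)^{\g[t]}$ which is homogeneous in degree and has weight $d\leqslant N$ is the symbol of a Segal--Sugawara vector of weight $d$.
\end{prop}

\begin{proof}
Symmetrization provides even $\g$-invariant vectors $S\in V$ of weight $d$ with symbol $P$. Choose one for which the largest degree $p$ of the vectors $yS$, $y\in t\g[t]$, is minimal. Then $p<\deg P$.

Suppose that these vectors are not all zero. Their components of degree $p$ define a parity-preserving invariant cocycle $\phi$ of weight $d$. Lemma~\ref{lem:key} for $\el=\h$ gives $\f(E_{NN}[1]S)=0$, and so $\bar\f\,\phi(E_{NN}[1])=0$. By Lemma~\ref{lem:stable}, we have $\phi(y)=yP_1$ for an even $\g$-invariant element $P_1$ of degree $p$ and weight $d$. Subtracting the symmetrization of $P_1$ from $S$ lowers $p$, a contradiction.
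\end{proof}

\subsection{The case $n=2$}

First we check that the element \eqref{psi} lies in $\z(\wh\q_n)$ for $n\geqslant2$. It is $\g$-invariant. Indeed, with $B=e_{ba}$, the odd derivation $\ad F_{ab}$ acts by $E\mapsto BF-FB$ and $F\mapsto BE+EB$, and the resulting terms cancel in pairs. The symbol of $\Psi$ is then $\g[t]$-invariant, and it projects to $p_3$.

By Propositions~\ref{prop:lift} and \ref{prop:levi} and Lemma~\ref{lem:chev}, some vector in $\z(\wh\q_n)$ of weight $3$ has the same symbol. The difference is an even $\g$-invariant of weight $3$ and degree at most $2$. By the description of invariant forms above, it is a combination of $S_1S_1'$ and $S_1''$, where $S_1=2\sum_iE_{ii}[-1]$. These lie in the centre, and hence so does $\Psi$.

Now let $n=2$ and put $c=\mu_1+\mu_2$. We compute $\f(\Psi)$ from the terms $A_{ij}B_{jk}C_{ki}$ of the trace, where $A,B,C\in\{E,F\}$. Since $F_{ii}[-1]^2=\mu_i'$, the terms with $i=j=k$ contribute $\mu_i^3-\mu_i\mu_i'$. The other terms with $i=1$ project to zero. For the remaining ones,
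\begin{align*}
\f(A_{22}B_{21}C_{12})&=A_{22}[B_{21},C_{12}],\qquad\quad \f(A_{21}B_{12}C_{22})=[A_{21},B_{12}]\,C_{22},\\
\f(A_{21}B_{11}C_{12})&=[A_{21},[B_{11},C_{12}]]+(-1)^{\bar B\bar C}[A_{21},C_{12}]\,B_{11}.
\end{align*}
Summed over the four words in \eqref{psi}, these give $-2\mu_1'\mu_2$, $-2\mu_1'\mu_2$ and $2\mu_1\mu_2'$, respectively. Therefore $\f(\z(\wh\q_2))$ contains $c$ and
\begin{equation}\label{w}
w=\f(\Psi)+cc'=\mu_1^3+\mu_2^3+3(\mu_1\mu_2'-\mu_1'\mu_2).
\end{equation}

\begin{prop}\label{prop:two}
Every element of $\f(\z(\wh\q_2))$ is a polynomial in $c^{-1}$, $c$, $w$ and their derivatives.
\end{prop}

\begin{proof}
Braces will denote differential polynomials. Put
\[
K=\CC\{c\}[c^{-1}],\qquad y=\mu_1-\mu_2,\qquad v=y+c'/c,\qquad u=v^2-2v'.
\]
Then $\Pi_2[c^{-1}]=K\{v\}$ and $w-\frac34cu\in K$. So the algebra $Z=\f(\z(\wh\q_2))[c^{-1}]$ contains $K\{u\}$, and we must prove equality.

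Setting the odd variables to zero turns an element of $\Sr((\q_2)_-)^{\q_2[t]}$ into an invariant of $\gl_2[t]$. Such invariants are differential polynomials in the trace and the determinant \cite[Sec.~3.4]{f}. Hence the top degree part of any element of $Z$ lies in $K\{y^2\}$.

Choose a complement $M$ to $\CC\{y^2\}$ in $\CC\{y\}$ which is graded by degree. Let $M_v$ be its image under $y\mapsto v$. Induction on the degree gives $\CC\{v\}=\CC\{u\}+M_v$, and so
\[
Z=K\{u\}+(Z\cap KM_v).
\]
The top degree part of a nonzero element of $KM_v$ is a nonzero element of $KM$. Since $KM\cap K\{y^2\}=0$, the second summand is zero.
\end{proof}

\subsection{Pfaffians}\label{subsec:pf}

Let $\Oc_n$ be the polynomial algebra in variables $\xi_i^{(a)}$ and $\omega_{ij}=-\omega_{ji}$, where $1\leqslant i,j\leqslant n$ and $a\geqslant0$. Give $\xi_i^{(a)}$ weight $a$ and $\omega_{ij}$ weight $0$. Define a derivation by
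\[
(\xi_i^{(a)})'=\xi_i^{(a+1)},\qquad \omega_{ij}'=\xi_i\xi_j'-\xi_i'\xi_j.
\]
It commutes with the action of ${\rm GL}_n$ for which each $\xi^{(a)}$ is a vector and $\omega$ is a bivector.

Take Grassmann variables $\theta_i$, and put $\Xi=\sum_i\xi_i\theta_i$ and $\Omega=\sum_{i<j}\omega_{ij}\theta_i\theta_j$. Then $\Omega'=\Xi\,\Xi'$. Define $P_I\in\Oc_n$, for increasing sequences $I$, by
\[
(1+\Xi)\,e^\Omega=\sum_IP_I\,\theta_I.
\]
Thus $P_I$ is the Pfaffian of $[\omega_{ij}]_{i,j\in I}$, bordered by the $\xi_i$ if $|I|$ is odd. In particular, it is irreducible for nonempty $I$. Set
\[
P_0=1,\qquad P_k=P_{(1,\dots,k)},\qquad P_k^*=P_{(1,\dots,k-1,k+1)}.
\]
The $P_k$ are semi-invariant under the Borel subgroup $B$ generated by the diagonal matrices and the substitutions $\xi_j\mapsto\xi_j+s\xi_i$ with $i<j$. Put $\Oc_n^\circ=\Oc_n[P_1^{-1},\dots,P_n^{-1}]$.

\begin{lemma}\label{lem:pf}
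The assignment $\mu_k\mapsto(\log P_{k-1}/P_k)'$ defines an isomorphism of graded differential algebras $\Pi_n\to(\Oc_n^\circ)^B$. Moreover, for $1\leqslant k<n$,
\begin{equation}\label{hir}
P_k(P_k^*)'-P_k'P_k^*=P_{k-1}P_{k+1}'-P_{k-1}'P_{k+1}.
\end{equation}
\end{lemma}

\begin{proof}
Invert $\xi_1$ and put $\rho=\xi_1'/\xi_1$. Define forms which do not involve $\theta_1$ by
\[
\Xi=\xi_1\theta_1+\bar\Xi,\qquad\Omega=\xi_1\theta_1\wt\Xi+\bar\Omega,\qquad\wt\Omega=\bar\Omega-\bar\Xi\,\wt\Xi.
\]
The equation $\Omega'=\Xi\,\Xi'$ gives
\begin{equation}\label{mou}
\wt\Xi'=\bar\Xi'-\rho\,(\bar\Xi+\wt\Xi),\qquad
\wt\Omega'=-\bar\Xi'\,\wt\Xi+\rho\,\bar\Xi\,\wt\Xi=\wt\Xi\,\wt\Xi'.
\end{equation}
By the first relation, $\Oc_n[\xi_1^{-1}]$ is freely generated over $\CC\{\xi_1\}[\xi_1^{-1}]$ by $\xi_2,\dots,\xi_n$ and the coefficients of $\wt\Omega,\wt\Xi,\wt\Xi',\dots$. By the second, these coefficients generate a differential algebra $\wt\Oc\cong\Oc_{n-1}$.

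The coefficient of $\theta_1$ in $(1+\Xi)e^\Omega$ is
\[
\xi_1(1+\wt\Xi-\bar\Xi\,\wt\Xi)\,e^{\bar\Omega}=\xi_1(1+\wt\Xi)\,e^{\wt\Omega}.
\]
Hence $P_{(1,I)}=\xi_1\wt P_I$. Identity \eqref{hir} holds for $k=1$ by definition. It follows for all $k$ by induction, because multiplying all the entries by $\xi_1$ multiplies both sides by $\xi_1^2$.

The substitutions $\xi_j\mapsto\xi_j+s\xi_1$ fix $\xi_1$ and $\wt\Oc$, and they translate $\xi_j/\xi_1$. Rescaling the first coordinate also fixes $\wt\Oc$. The invariants of these transformations therefore form $\CC\{\rho\}\otimes\wt\Oc$. The group ${\rm GL}_{n-1}$ acts on $\wt\Oc$ in the standard way, so the first claim follows by induction on $n$.
\end{proof}

We identify $\Pi_n$ with $(\Oc_n^\circ)^B$ and put
\[
\Rc_n=\Oc_n[P_n^{-1}]^{{\rm GL}_n}\subset\Pi_n.
\]

\begin{prop}\label{prop:in}
The algebra $\Rc_n$ contains $\f(\z(\wh\q_n))$ and all the $W_k$.
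\end{prop}

\begin{proof}
Let $e_k\in\gl_n$ be the simple root vector with $e_k\xi_k=\xi_{k+1}$. An element of $\Pi_n$ killed by $e_1,\dots,e_{n-1}$ is ${\rm GL}_n$-invariant. Each irreducible factor of its denominator then spans a ${\rm GL}_n$-stable line. This excludes $P_k$ for $k<n$, so the element lies in $\Rc_n$.

We have $e_kP_j=\delta_{jk}P_k^*$. So $e_k$ kills $\mu_j$ for $j\ne k,k+1$, and \eqref{hir} gives
\[
e_k\mu_k=-e_k\mu_{k+1}=g,\qquad g=(\mu_k+\mu_{k+1})\,G,\qquad G=\frac{P_{k-1}P_{k+1}}{P_k^2}.
\]
Note that $G'=(\mu_k-\mu_{k+1})\,G$. To lighten the notation, write $\mu_1,\mu_2$ for $\mu_k,\mu_{k+1}$. Then $e_kc=0$, and \eqref{w} gives
\[
e_kw=3\big((\mu_1-\mu_2)\,cg+c'g-cg'\big)=0.
\]
Apply Proposition~\ref{prop:levi} with a single block $\q_2$ in positions $k,k+1$, and then Proposition~\ref{prop:two}. We find that $e_k$ kills $\f(\z(\wh\q_n))$.

Next let $\Lambda_i=(\tau-\mu_i)^{-1}(\tau+\mu_i)=2(1-\tau^{-1}\mu_i)^{-1}-1$. Then
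\[
\Lambda_2^{-1}\,e_k(\Lambda_2)=-2(\tau+\mu_2)^{-1}g\,(\tau-\mu_2)^{-1}\tau,\qquad
e_k(\Lambda_1)\,\Lambda_1^{-1}=2(\tau-\mu_1)^{-1}g\,(\tau+\mu_1)^{-1}\tau.
\]
Thus $e_k(\Lambda_2\Lambda_1)=0$ is equivalent to
\[
(\tau-\mu_2)\,g^{-1}(\tau+\mu_2)=(\tau+\mu_1)\,g^{-1}(\tau-\mu_1).
\]
This reduces to $(c/g)'=(\mu_2-\mu_1)\,c/g$, which holds because $c/g=G^{-1}$. Hence $e_k$ kills the operator \eqref{lax}.
\end{proof}

\begin{prop}\label{prop:R}
The graded algebra $\Rc_n$ is isomorphic to the algebra of invariants in Theorem~\ref{thm:sp}. Moreover, $\varrho(\Rc_{n+1})=\Rc_n$.
\end{prop}

\begin{proof}
If $n=2m$, then ${\rm GL}_n$ acts transitively on the bivectors with $P_n\ne0$, with stabilizer ${\rm Sp}_{2m}$. Fixing $\omega$ gives the isomorphism, with $v_a=\xi^{(a)}$.

If $n=2m+1$, then $P_n\ne0$ means that $\CC^n=\CC\xi\oplus H$, where $\omega$ is a nondegenerate bivector in $H$. The group ${\rm GL}_n$ acts transitively on such pairs $(\xi,\omega)$, again with stabilizer ${\rm Sp}_{2m}$. Fixing the pair gives the isomorphism, with $\xi^{(a)}=u_a\xi+v_a$ for $a\geqslant1$.

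By the first fundamental theorem, $\Rc_n$ is generated by the pairings $\langle v_a,v_b\rangle$, together with the $u_a$ if $n$ is odd.

Label the coordinates for $\Oc_{n+1}$ by $0,1,\dots,n$. Consider the differential homomorphism $\Oc_{n+1}\to\Oc_n$ given by $\xi_0\mapsto1$ and $\omega_{0i}\mapsto\xi_i$. By the proof of Lemma~\ref{lem:pf}, it sends $P_{k+1}$ to $P_k$, so it induces $\varrho$. It is ${\rm GL}_n$-equivariant, and hence maps $\Rc_{n+1}$ into $\Rc_n$. Geometrically, it replaces the data $(\xi^{(a)},\omega)$ by
\[
\wh\xi=b+\xi,\qquad \wh\xi^{(a)}=\xi^{(a)}\quad(a\geqslant1),\qquad\wh\omega=\omega+b\wedge\xi,
\]
where $b$ is the new basis vector.

For odd $n$, the space $\CC^{n+1}$ is the orthogonal sum of $H$ and the plane spanned by $b$ and $\xi$. The pairings of the $\wh\xi^{(a)}$ are then $\pm u_a$ and $\langle v_a,v_{a'}\rangle$ with $a,a'\geqslant1$.

For even $n$, projection along $\wh\xi$ onto $\CC^n$ sends $\wh\omega$ to $\omega$, and it sends $\wh\xi^{(a)}$ to $v_a$ for $a\geqslant1$. The functional which annihilates $\wh\omega$ and equals $1$ on $\wh\xi$ restricts to $\pm\langle v_0,\cdot\rangle$ on $\CC^n$. So the generators of $\Rc_{n+1}$ map to $\langle v_a,v_{a'}\rangle$ and $\pm\langle v_0,v_a\rangle$ with $a,a'\geqslant1$.

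In both cases we obtain all the generators of $\Rc_n$.
\end{proof}

\subsection{Conclusion of the proof}

Let $\mathcal W_n\subset\Pi_n$ be the differential subalgebra generated by the $W_k$ with $k$ odd. By Proposition~\ref{prop:in}, both $\mathcal W_n$ and $\f(\z(\wh\q_n))$ lie in $\Rc_n$. Define integers $h_d$ by
\[
\sum_{d\geqslant0}h_d\,q^d=\prod_{j\geqslant1}(1-q^j)^{-\lceil j/2\rceil}.
\]
Fix a weight $d$ and take $N\geqslant\max(d,n)$. We compare the weight $d$ components of the three algebras for $\q_N$.

The generators of $\Rc_N$ are indexed by pairs $0\leqslant a<b$ and have weight $a+b$. There are $\lceil j/2\rceil$ of weight $j$. So the component of $\Rc_N$ has dimension at most $h_d$.

There are also $\lceil j/2\rceil$ polynomials $p_r^{(a)}$ of weight $j$ with $r$ odd. By Lemma~\ref{lem:stable}(i) and Proposition~\ref{prop:lift}, the component of $\f(\z(\wh\q_N))$ has dimension at least $h_d$. The same bound holds for $\mathcal W_N$. Indeed, \eqref{qk} shows that the top degree parts of the $W_k^{(a)}$, with $k$ odd, arise from the $p_r^{(a)}$ by an invertible triangular substitution. Hence the three components coincide.

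Now apply $\varrho^{N-n}$. It maps $\Rc_N$ onto $\Rc_n$ by Proposition~\ref{prop:R}. It maps $\f(\z(\wh\q_N))$ into $\f(\z(\wh\q_n))$ by Proposition~\ref{prop:levi}. It also maps each $W_k$ to $W_k$. Since $d$ was arbitrary,
\[
\f(\z(\wh\q_n))=\mathcal W_n=\Rc_n.
\]
Together with Propositions~\ref{prop:levi}, \ref{prop:in} and \ref{prop:R}, this proves both theorems.\qed

\appendix

\section{A counterexample for $\osp_{2m|2n}$}

Now let $\g=\osp_{2m|2n}$ with $m\geqslant2$ and $n\geqslant1$, and identify $\g$ with $\g^*$. Define $\Ac_\chi$ and $\overline\Ac_\chi$ as in Section~4, using the centre at the critical level. Conjecture~5.3 of \cite{mnr} asserts that $\gr\Ac_\chi=\overline\Ac_\chi$ for all even $\chi$.

\begin{thm}
If $\chi\in\g_{\bar0}$ is nilpotent and nonzero, then $\gr\Ac_\chi\ne\overline\Ac_\chi$.
\end{thm}

\begin{proof}
Let $x_1,\dots,x_m,y_1,\dots,y_n$ be the standard coordinates on the Cartan subalgebra $\h$. We use three known facts.

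First, by \cite[Theorem~2.1]{mnr}, the vector $S=2\Phi_4-\Phi_2^2$ of that paper has a symbol $P\in\Sr^4(\g)^\g$ with $P|_\h=\sum x_i^4-\sum y_j^4$. Second, by \cite[Theorems~3.1 and 4.1]{lmz}, there is a Segal--Sugawara vector $T$ whose symbol $R\in\Sr^d(\g)^\g$ has degree $d=m(2n+1)$ and satisfies
\[
R|_\h=x_1\cdots x_m\prod_{i,j}(x_i^2-y_j^2).
\]
Third, by \cite{s3}, the restriction to $\h$ of any invariant has the form $f_0+Rf_1$. Here $f_0$ and $f_1$ are symmetric in the $x_i^2$ and in the $y_j^2$.

We form the Poisson bracket of $S$ and $T$; cf.\ \cite[Ch.~8]{f}. Regard them as elements of the vacuum module at a level differing from the critical one by $\varepsilon$. The vertex algebra product $S_{(0)}T$ is divisible by $\varepsilon$. For $X\in\g$ and $r\geqslant0$, the commutator formula shows that $X[r]S_{(0)}T$ is divisible by $\varepsilon^2$. So the coefficient of $\varepsilon$ in $S_{(0)}T$ is a Segal--Sugawara vector $Y$, of weight $d+3$.

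Each occurrence of the level removes two factors. Hence $Y$ has degree at most $d+2$, and its component of that degree comes from a single contraction. Up to a nonzero scalar, it is $\eta(X)[X']$, where
\[
\eta=\langle\nabla R,\,d\,\nabla P\rangle
\]
is an invariant polynomial one-form on $\g$.

Apply \eqref{ev} with $\ell=1$ to $Y$, and take the coefficient of $(z_1-u)^{-d-2}$. It belongs to $\Ac_\chi$ and has degree at most $d+1$. Up to the same scalar, its component of degree $d+1$ is $\partial_\chi I-\eta[\chi]$, where $I(X)=\eta(X)[X]$ is invariant. If the conjecture holds for $\chi$, then $\eta[\chi]\in\overline\Ac_\chi$.

An $\mathfrak{sl}_2$-triple containing $\chi$ grades $\overline\Ac_\chi$ by the number of derivatives $\partial_\chi$. So $\eta[\chi]=\sum_ia_i\,\partial_\chi b_i$ for some homogeneous invariants $a_i,b_i$. The equivariant map
\[
\zeta\mapsto\eta[\zeta]-\sum_ia_i\,\partial_\zeta b_i,\qquad\zeta\in\g,
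\]
has $\chi$ in its kernel. Since $\g$ is simple, $\eta=\sum_ia_i\,db_i$.

Restrict this identity to $\h$ and take the part which is odd in $x_1$. By the third fact and a count of degrees,
\begin{equation}\label{res}
\eta/R=f\,d\log R+(\text{a polynomial form}),\qquad f=\alpha\sum x_i^2+\beta\sum y_j^2,
\end{equation}
for some constants $\alpha$ and $\beta$. On the other hand, the definition of $\eta$ shows that $\eta/R$ is a nonzero multiple of
\[
\sum_ix_i\,dx_i+2\sum_{i,j}\frac{x_i^3\,dx_i-y_j^3\,dy_j}{x_i^2-y_j^2}.
\]
This form has no pole along $x_1=0$, so $f$ vanishes on that hyperplane. As $m\geqslant2$ and $n\geqslant1$, we get $f=0$. But the form does have a pole along $x_1=y_1$, contradicting \eqref{res}.
\end{proof}

The theorem concerns the particular algebra $\Ac_\chi$. It does not decide whether some other commutative subalgebra of $\U(\g)$ quantizes $\overline\Ac_\chi$.

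\end{document}
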